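# Simplicial hyperplane arrangements of rank at least nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the real simplicial hyperplane arrangements of every rank $n\ge 9$ that are irreducible. Up to linear isomorphism they are the braid arrangement $A_n$ and the $n+1$ arrangements between $D_n$ and $B_n$. The arrangement $E_8$ shows that the bound nine is sharp. The proof uses neither a computer nor a classification in rank three.

## 1. Introduction

A finite set of linear hyperplanes in $\mathbb R^n$ is a *simplicial arrangement of rank $n$* if every chamber is an open simplicial cone. It is *irreducible* if it is not a product. The *classical* examples are the following, listed by their defining forms:

$$A_n=\{x_i-x_j:0\le i<j\le n\}\quad(x_0=0),$$

$$D_n^k=\{x_i\pm x_j:1\le i<j\le n\}\cup\{x_1,\dots,x_k\}\quad(0\le k\le n).$$

The classification of simplicial arrangements is an open problem going back to Melchior [M]. There are catalogues of examples in rank three [G, C1] and rank four [GS]. Work in these ranks continues [Ge, C2, JP], and a new rank-three example was found in 2026 [S].

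In higher rank, the best previous results assume extra structure.

- Cuntz and Heckenberger [CH] classified the *crystallographic* arrangements, which satisfy a strong integrality condition. In rank at least nine the irreducible ones are classical. Their proof depends on a computer enumeration in ranks up to eight.
- Cuntz and Mücksch [CM] classified the *supersolvable* simplicial arrangements.

To my knowledge, without such hypotheses it was not known in any rank $n\ge4$ even that there are finitely many irreducible simplicial arrangements. We remove all extra hypotheses in rank at least nine.

**Theorem.** *Every irreducible simplicial arrangement of rank $n\ge9$ is linearly isomorphic to $A_n$ or to $D_n^k$ for some $0\le k\le n$.*

The statement fails for $n=8$, since $E_8$ has $120>8^2$ hyperplanes. We do not classify ranks three to eight.

**Corollary.** *For $n\ge9$ there are exactly $n+2$ irreducible simplicial arrangements of rank $n$, up to either linear or combinatorial isomorphism. Each has at most $n^2$ hyperplanes and is a restriction of a Weyl arrangement.*

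*Proof.* The classical arrangements are irreducible and have distinct numbers of hyperplanes. The arrangement $D_n^k$ is the restriction of $D_{n+k}^0$ obtained by equating $k$ disjoint pairs of coordinates, so it is simplicial. ∎

Manecke and Sanyal conjectured that every strongly inscribable arrangement of rank at least three is combinatorially a restriction of a reflection arrangement. They proved that such arrangements are simplicial [MS]. The corollary therefore proves their conjecture for irreducible arrangements of rank at least nine.

**Method.** The strategy loosely parallels Xu's bound on Picard numbers of Calabi–Yau threefolds [X], which suggested looking for independent blocks. Xu encodes simultaneous contractions by the faces of a simple polytope and counts its polygons, following Nikulin [N]. He then finds independent blocks around a bounded core and counts the blocks locally over that core.

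Here the simple polytope is the zonotope of the arrangement. The core is a contraction of rank three, and the blocks are the irreducible factors of the contracted face. We choose the blocks as small as possible. A count of polygons then finds a place in the core where either the arrangement is forced to be classical, or the blocks have total rank at most five. The bound is thus $3+5=8$. No theorem of [X] is used. The diagrams we use are the Coxeter graphs of [CM].

## 2. Configurations and blocks

Replace each hyperplane by the point of $\mathbb P(V)$ given by its defining form, where $V$ is the dual space. We call the resulting set $R$ a *configuration*. **All configurations below come from simplicial arrangements.** A *root* is any vector representing a point of $R$.

A *flat* is the set of points of $R$ in a linear subspace, and $\langle\,\cdot\,\rangle$ denotes the flat spanned by given roots. The *contraction* $R/F$ is the image of $R\setminus F$ modulo the span of the flat $F$. Flats correspond to localizations of the arrangement, and contractions to restrictions. We use the same letter for a root and its images.

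A configuration is reducible if it is the union of two nonempty flats with independent spans. Every configuration is the direct sum of its irreducible *components*.

A *line* is a flat of rank two. It is *ordinary* if it has two points and *long* otherwise, so the long lines are the irreducible ones. The points of a line are cyclically ordered. In rank three, so are the lines through a point.

A *simple system* consists of the inward normals of a chamber. Its *diagram* joins two roots if they span a long line. We use the following known facts; see [CM, §§2–3].

**(S1)** A basis consisting of roots is a simple system if and only if the coordinates of every root are all $\ge0$ or all $\le0$. Consecutive points of a line, with suitable signs, form a simple system of that line.

**(S2)** Flats and contractions are simplicial. A subset of a simple system is a simple system of the flat $F$ it spans, and the other roots give a simple system of $R/F$. Conversely, any simple systems of $F$ and of $R/F$ arise together in this way.

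**(S3)** Crossing the wall of a simple root $a$ replaces $a$ by $-a$. It replaces each other simple root $b$ by $b+ta$, where $t\ge0$ is the largest number for which this is a root.

**(S4)** If $R$ is irreducible, then all its diagrams are connected and all its contractions by proper flats are irreducible [CM, Lemmas 3.5 and 3.11]. Hence the connected components of a diagram span the components of the configuration.

By (S2), two consecutive ordinary lines through a point in rank three give a disconnected diagram. Thus:

**(S5)** In an irreducible configuration of rank three, two consecutive lines through a point are never both ordinary.

### Blocks

Let $R$ be irreducible, let $F$ be a proper flat, and put $B=R/F$. The components of $F$ are called *blocks*.

Let $L$ be an irreducible flat of $B$, such as a point or a long line. Its *preimage* is the flat $G\supset F$ with $G/F=L$. Exactly one component of $G$ is not contained in $F$. We call it the *lift* $\widehat L$. The other components of $G$ are blocks.

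A block is *attached* to $L$ if it lies in $\widehat L$, and otherwise it *misses* $L$. Every block is attached to $B$. A block attached to a point of $L$ is attached to $L$.

**Lemma 2.1.**

(a) *A block attached to an irreducible flat $L$ is attached to some point of every simple system of $L$. In particular, a block attached to a long line cannot miss two consecutive points.*

(b) *Two points attached to the same block span a long line.*

*Proof.* (a) Lift the simple system by (S2). The resulting diagram of $\widehat L$ is connected and has no edges between different blocks. So each of its blocks is adjacent to a lifted root.

(b) The two lifts meet, so they lie in one component of the preimage of the line. The line is a contraction of that component, and is irreducible by (S4). ∎

To *open* a block $C$ is to replace it in $F$ by a corank-one flat of $C$, for instance by omitting one of its simple roots. This gives a flat $F'$ and a point $\alpha$ of $B'=R/F'$ with $B'/\alpha=B$. The points of $B$ correspond to the lines of $B'$ through $\alpha$. Every block $C'\ne C$ remains a block and misses $\alpha$.

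**Lemma 2.2.** *The line through $\alpha$ corresponding to $u\in B$ is long exactly when $C$ is attached to $u$. If $u'$ is next to $\alpha$ on this line, then a block $C'\neq C$ is attached to $u'$ exactly when it is attached to $u$.*

*Proof.* If $C\subset\widehat u$, the line is a contraction of $\widehat u$. It is then long with lift $\widehat u$, and we apply Lemma 2.1(a) to $\{\alpha,u'\}$. Otherwise the line is the direct sum of $\alpha$ and $u'$, and $u'$ has lift $\widehat u$. ∎

## 3. Rectangles

Consider an irreducible configuration of rank three with an ordinary line $\{a,b\}$. Extend $\{a,b\}$ to a simple system $\{a,b,v\}$. Write the points other than $a,b$ as $v+pa+cb$, and let $S$ be the set of pairs $(p,c)$.

By (S2), all four choices $\{\pm a,\pm b\}$ extend to simple systems by a root of this form. By (S1), $S$ therefore contains the four corners of its bounding box. The box is nondegenerate by irreducibility. Rescale $a$ and $b$ so that it is $[0,1]^2$.

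We call this the *rectangle of $(a,b)$*. Horizontal lines pass through $a$ and vertical lines pass through $b$. The four sides are the lines next to $ab$ in the pencils at $a$ and at $b$. Hence:

**(R)** If $ab$ is ordinary, each line next to $ab$ at $a$ meets each line next to $ab$ at $b$ in a point of the configuration.

A *row* is a nonempty horizontal section of $S$. If the contraction by $a$ has $m$ points, there are $m-1$ rows. A point is *inner* if $0<p<1$, and is a *side point* otherwise. The top or bottom row is *thin* if it has no inner point.

A rectangle with three rows is *standard* if its top and bottom rows are thin and its middle row consists of $(\frac12,\frac12)$ and possibly side points.

**Lemma 3.1.**

(a) *If there are two rows, both are thin and the configuration is $A_3$.*

*Now suppose there are three rows.*

(b) *If the top and bottom rows are thin, the rectangle is standard.*

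(c) *If the middle row has a side point, the rectangle is standard.*

(d) *If the middle row is a single point, that point is $(\frac12,\frac12)$, and every inner point of $S$ has $p=\frac12$.*

*Proof.* (a) The lines from $(0,0)$ to the top points with $p>0$ are ordinary and consecutive. By (S5) there is only one. The bottom row is treated in the same way. The six resulting points form $A_3$.

(b) Vertical lines through inner points are ordinary, so by (S5) there is at most one inner point $t$. If there is none, we may assume by symmetry that the middle row contains a point $(1,c)$. The lines from $(0,0)$ to $(1,c)$ and to $(1,1)$ then contradict (S5). So $t$ exists.

If $t$ is off the diagonal through $(0,0)$, there are at least two lines of positive finite slope through $(0,0)$, and all are ordinary. This again contradicts (S5). By symmetry $t$ lies on both diagonals.

(c) We may assume that $q=(0,c)$ is in the middle row. Put $q'=(1,1)$. The line $qq'$ is ordinary.

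Suppose the top row has an inner point $t$. At each of $q$ and $q'$, take the line whose slope is next larger than that of $qq'$. Both slopes are finite, because of the lines joining $q$ to $t$ and $q'$ to $(0,0)$. Over $0\le p\le1$ the first line lies strictly above the second. Neither passes through $a$ or $b$. This contradicts (R).

So the top row is thin. By symmetry so is the bottom row, and (b) applies.

(d) Let $o$ be the middle point. It is inner by (c). The line $ao$ is ordinary, so by (R) the line of least positive slope through $o$ contains both a top point and a bottom point. Minimality of the slope forces these to be $(1,1)$ and $(0,0)$. By symmetry $o$ lies on both diagonals.

The lines from $(0,0)$ to inner top points are now ordinary, so there is at most one inner top point $t$. Likewise there is at most one inner bottom point $s$.

Suppose $t$ exists and is not directly above $o$. The lines from $t$ to $(0,0)$, $(1,0)$, $o$ and $b$ are then distinct. A nonhorizontal line through $t$ can be long only if it contains $s$. So at most one of at least four consecutive lines is long, contrary to (S5). The same argument applies to $s$. ∎

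## 4. Lifting classical contractions

We identify the points of $A_r$ with the edges of a complete graph on $r+1$ vertices.

**Lemma 4.1.** *If $R$ is irreducible and has a contraction $A_r$ with $r\ge3$, then $R$ is of type $A$.*

*Proof.* By induction we may assume that $R/\alpha=A_r$ for a point $\alpha$. Let $T$ be the set of edges attached to $\alpha$. By Lemma 2.1, $T$ is nonempty, has no two disjoint edges, and never contains exactly one edge of a triangle.

It follows that $T$ is the full star of one vertex. Indeed, we may assume $01,02\in T$. For $l\ge3$ we have $1l\notin T$, so $0l\in T$. Every edge not containing $0$ is disjoint from one of these edges.

The flat on the vertices $1,\dots,r$ is missed by $\alpha$, so its lift projects isomorphically onto it. We can therefore choose coordinates in which the points of $R$ are
$$\alpha,\qquad x_i-x_j,\qquad x_i+s\alpha\quad(s\in S_i),$$
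where $1\le i,j\le r$ and $|S_i|\ge2$.

In the flat spanned by $\alpha,x_i,x_j$, the rectangle of $(\alpha,x_j-x_i)$ has the two rows $S_i$ and $S_j$. By Lemma 3.1(a), all the $S_i$ equal one set $\{s,s'\}$. So $R$ consists of the differences of $x_1,\dots,x_r,-s\alpha,-s'\alpha$. ∎

**Lemma 4.2.** *Let $R$ be irreducible and let $L$ be a three-point line of $R/F$. Then one of the following holds.*

(i) *The lift $\widehat L$ is of type $A$.*

(ii) *Exactly one block is attached to $L$, and it is attached to all three points.*

*Proof.* We may assume $R=\widehat L$. If there are no blocks, then $R=A_2$.

If some block misses a point of $L$, open it. By Lemma 2.2 we get a rectangle with two rows. Lemmas 3.1(a) and 4.1 give (i).

It remains to exclude two blocks $C,C'$ that are both attached to all three points. Open $C$. The points other than $\alpha$ can be written $e_i+s\alpha$ with $s\in S_i$, where $e_1+e_2+e_3=0$ and $|S_i|\ge2$.

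By Lemma 2.2 the points given by the extremes of each $S_i$ are attached to $C'$. Any two of them therefore span a long line. Hence $S_3$ contains both $-\min S_1-\min S_2$ and $-\max S_1-\max S_2$. This gives
$$\operatorname{diam}S_3\ge\operatorname{diam}S_1+\operatorname{diam}S_2.$$
The same holds after permuting the indices, which is impossible for positive diameters. ∎

In case (i), the vertices of the complete graph $\widehat L$ are divided into three nonempty *parts*. The blocks attached to $L$ are the complete graphs on the parts of size at least two. Each point of $L$ corresponds to two parts and is attached to exactly their blocks. In both cases we obtain:

**(T)** Two points of a three-point line share at most one block. At most one block attached to the line misses a given point of it.

**Proposition 4.3.** *If $R$ is irreducible and has a classical contraction of rank $r\ge4$, then $R$ is classical.*

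*Proof.* By induction and Lemma 4.1, we may assume $R/\alpha=D_r^k$. Let $T$ be the set of points attached to $\alpha$.

*Case 1: $T$ contains no point $x_i\pm x_j$.*

Fix $i$ and consider a chamber of $D_r^k$ on which all other coordinates exceed $|x_i|$. The only coordinate hyperplane that can be a wall is $x_i$. By Lemma 2.1(a), $x_i$ is present and belongs to $T$.

As in Lemma 4.1, choose coordinates so that all $x_i-x_j$ are roots of $R$. Let the points over $x_i$ be $x_i+s\alpha$ with $s\in S_i$. In the flat spanned by $\alpha,x_i,x_j$, the rectangle of $(\alpha,x_j-x_i)$ has bottom row $S_i$ and top row $S_j$. Its middle row is the single point over $x_i+x_j$.

All the $S_i$ thus have the same extremes. After adding a common multiple of $\alpha$ to the $x_i$ and rescaling $\alpha$, these are $\pm1$. By Lemma 3.1(d), $R$ consists of all $x_i\pm x_j$, all $x_i\pm\alpha$, the point $\alpha$, and some of the $x_i$. This is classical.

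*Case 2: $T$ contains some $x_i\pm x_j$.*

For each sign vector $\varepsilon$, the points $\varepsilon_ix_i-\varepsilon_jx_j$ form a flat of type $A_{r-1}$. By the argument in Lemma 4.1, $T$ meets this flat in a full star or not at all.

Suppose the star for one $\varepsilon$ has centre $1$. Changing a sign $\varepsilon_j$ with $j\ne1$ preserves $r-2\ge2$ of its edges, so the new star has the same centre. Thus $T$ contains every $x_1\pm x_j$ and no $x_i\pm x_j$ with $i,j\ge2$. By Lemma 2.1(b) it contains no $x_j$ with $j\ge2$.

The flat $D$ on the coordinates $x_2,\dots,x_r$ therefore lifts isomorphically, and we identify it with its lift. Apply Lemma 3.1(a) to the lifts of the three-point lines through $x_1\pm x_j$ and $x_1\pm x_l$, for $j\ne l$. This gives vectors $y,y'$ over $x_1$ such that $R$ consists of
$$D,\qquad y-y',\qquad y\pm x_j,\qquad y'\pm x_j\quad(j\ge2),$$
together with a possibly empty set $E$ of further points in the span of $y,y'$.

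The flat $G$ spanned by $y,y',x_2,x_3$ is irreducible and has at least eleven points, so it is not $A_4$. By Lemma 4.1, $G/(x_2-x_3)$ is not $A_3$.

In this contraction the rectangle of $(y-y',x_2)$ has thin top and bottom rows, with $E$ between them. So $E$ is nonempty. By Lemma 3.1(b) it consists of $y+y'$ and possibly one or both of $y,y'$. Hence $R$ is classical. ∎

## 5. Four-point lines

**Lemma 5.1.** *Let $R$ have rank four and a simple system whose diagram is the path $u,\alpha,v,w$. Suppose $\langle u,\alpha,v\rangle$ is $A_3$. Then $R$ is classical under either of the following conditions.*

(i) *The contraction $R/\langle u,\alpha\rangle$ has at most four points.*

(ii) *In $\langle\alpha,v,w\rangle$, the rectangle of $(\alpha,w)$ either has two rows, or has three rows and a side point in the middle row.*

*Proof.* Write the flat $A_3$ as $\{y_i,\ y_i-y_j\}$, with
$$v=y_1,\qquad \alpha=y_2-y_1,\qquad u=y_3-y_2.$$
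The flat $\langle u,\alpha,w\rangle$ is $A_2\oplus\{w\}$. Write every other point as $\sum p_iy_i+cw$ with $\sum p_i=1$, and call $c$ its *height*.

Crossing walls in this $A_2$ shows that $\{y_k-y_j,\ y_j-y_i,\ y_i,\ w\}$ is a simple system for every ordering $i,j,k$. So all $p_i\ge0$ and $c\ge0$. Crossing $w$ in these systems shows that the greatest height is attained on each line $\langle y_i,w\rangle$. Scale $w$ so that this height is $1$.

For $J\subset\{1,2,3\}$, let $h(J)$ be the least positive height of a point with $p$ supported in $J$. We claim that, for $i\ne j$,
$$h(\{i\})=h(\{i,j\})\quad\Longrightarrow\quad h(\{i\})=h(\{1,2,3\}).\tag{1}$$

Take $i=1$ and $j=2$. Crossing $y_1$ in the original simple system gives
$$\{y_3-y_2,\ y_2,\ -y_1,\ w'\},\qquad w'=w+y_1/h(\{1\}).$$
For $t>0$, a root $w'+ty_2$ would have height below $h(\{1,2\})$, and a root $w'+t(y_3-y_2)$ would have $p_2<0$. Hence $\langle y_2,y_3,w'\rangle=A_2\oplus\{w'\}$.

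Crossing $y_2$ and then $y_3$ therefore gives the simple system
$$\{y_3-y_2,\ y_2-y_1,\ -y_3,\ w'\}.$$
Its first three roots have coefficient sum at most zero. By (S1), every root $w+\sum q_iy_i$ has $\sum q_i\le1/h(\{1\})$. This proves (1).

*Assume (i).* If the contraction has three points, Lemma 4.2 shows that $R$ is of type $A$, because the block $\langle u,\alpha\rangle$ misses $w$.

Otherwise there are exactly three heights $0<c<1$. By (1), $h(\{i,j\})=c$ for every pair. The contraction $R/(y_i-y_j)$ has a rectangle whose coordinates are $p_k$ and height. Its middle row has a side point, so it is standard.

Thus $c=\frac12$, and the points of heights $0$ and $1$ are just the $y_i$ and the $y_i+w$. At height $\frac12$, every $p_k$ lies in $\{0,\frac12,1\}$. Lemma 3.1(b), applied in $\langle y_i,y_j,w\rangle$, shows that $y_i+y_j+w$ is a root. In the coordinates $x_i=y_i+w/2$ and $x_4=w/2$, the configuration is classical.

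*Assume (ii).* If there are two rows, (1) shows that the only heights are $0$ and $1$. Then (i) holds.

Otherwise the rectangle is standard by Lemma 3.1(c). By (1), no height lies in $(0,\frac12)$.

Put $z_i=y_i+w$. The line $z_1z_2$ has three points. Crossing $z_1$ in the simple system $\{z_3-z_2,z_2-z_1,z_1\}$ of $\langle z_1,z_2,z_3\rangle$ therefore gives $\{z_3-z_2,z_2,-z_1\}$. By (S1), the only point of height $1$ with $p_1>0$ is $z_1$. In the same way, the only one with $p_2>0$ is $z_2$. So $\langle z_1,z_2,z_3\rangle$ is $A_3$.

We may now apply (1) with $z_i,-w$ in place of $y_i,w$. This exchanges the heights $c$ and $1-c$, so no height lies in $(\frac12,1)$. Hence (i) holds. ∎

**Lemma 5.2.** *Let $R$ be irreducible, and let $v,w$ be consecutive points of a four-point line $L$ of $R/F$. Suppose that two distinct blocks $C_1,C_2$ are attached to $v$ and miss $w$.*

(a) *No third block is attached to $v$ and misses $w$.*

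(b) *If $C_1$ has rank at least two, then $C_2$ has rank one and no other block is attached to $L$.*

*Proof.* We may assume $R=\widehat L$. Suppose that a third block as in (a) exists, or that $C_1$ has rank at least two.

Lift $\{v,w\}$ to a simple system of $R$. The diagram on $v$ and the simple roots of $C_1$ is connected. Open $C_1$ by omitting a root $\alpha$ whose removal leaves this diagram connected. The new contraction has the path $\alpha,v,w$ as its diagram.

At least two of the new blocks are attached to $v$ and miss $w$. One is $C_2$, and another is the third block or a remaining piece of $C_1$. By (T), the line $vw$ in the new contraction has at least four points. The rectangle of $(\alpha,w)$ has three rows, so it is standard by Lemma 3.1(c). In particular the line $\alpha v$ has three points.

The block $C_2$ is attached to this line and misses $\alpha$. By Lemma 4.2 its lift is of type $A$. This lift is the original $\widehat v$. A corank-one flat in type $A$ has at most two components, so only $C_1$ and $C_2$ are attached to $v$. This proves (a).

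For (b), the diagram of $\widehat v$ is a path with $C_1$ on one side of $v$ and $C_2$ on the other. Contract all simple roots except $w$, $v$ and the two roots of $C_1$ nearest to $v$. The result satisfies Lemma 5.1(i). By Proposition 4.3, $R$ is classical. It is some $D_r^k$, because $L$ has four points.

After changes of sign, $F$ consists of the roots vanishing on a plane of the following form. The coordinates equal $y$ on an index set $N_y$, equal $z$ on a set $N_z$, and vanish on the remaining set $N_0$. The points of $L$, in cyclic order, are $y,\ y+z,\ z,\ y-z$.

The lift of $y$ is a component of the flat on the coordinates $N_y\cup N_0$. It cannot be of type $A$ and rank at least four. The same holds for $z$. So $v=y\pm z$, the blocks $C_1,C_2$ are those on $N_y$ and $N_z$, and we may assume $w=z$.

The block on $N_z$ misses $z$, so the flat on the coordinates $N_z\cup N_0$ is reducible. This forces $|N_z|=2$ and $N_0=\varnothing$, which proves (b). ∎

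## 6. Counting polygons

In rank three, a line with $m$ points corresponds to two opposite $2m$-gons of the zonotope. The next lemma applies a discharging argument to Melchior's form of Euler's formula.

**Lemma 6.1.** *An irreducible configuration of rank three has an ordinary line. It also contains one of the following.*

(I) *A simple system $\{u,v,w\}$ such that $uw$ is ordinary, $uv$ has three points, and $vw$ has three or four points.*

(II) *A five-point line with points $p_j$ in cyclic order, and points $q_j$, indexed by $j\in\mathbb Z/5$, such that:*

- *each line $p_jq_j$ is ordinary;*
- *each triple $\{p_j,p_{j\pm1},q_j\}$, with suitable signs, is a simple system;*
- *$\ell_j=\{q_{j-1},p_j,q_{j+1}\}$ is a three-point line for every $j\ne0$.*

*Proof.* The arrangement triangulates the two-sphere. A line with $m$ points gives two vertices of degree $2m$, which we call $m$-vertices. Give each $m$-vertex the charge $3-m$. By Euler's formula the total charge is $6$, so there is a $2$-vertex. By (S4), a triangle has at most one $2$-vertex.

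Suppose (I) does not occur. Each $2$-vertex sends charge $\frac14$ through each of its four triangles, as follows.

- If the triangle has a $3$-vertex, all the charge goes to its remaining vertex, which has $m\ge5$.
- Otherwise each of the other two vertices receives $\frac18$.

The $2$-vertices and $3$-vertices end with charge zero. A $4$-vertex receives at most $1$. An $m$-vertex with $m\ge6$ receives at most $m/2\le m-3$. Since the total is positive, some $5$-vertex receives more than $2$.

At least nine of its ten triangles then contain a $2$-vertex. So its ten neighbours alternate between $2$-vertices and other vertices. Each of the five other neighbours lies in two of these triangles. The two triangles together deliver $\frac12$ if that neighbour is a $3$-vertex, and $\frac14$ otherwise. So at least four of these neighbours are $3$-vertices.

Let the $p_j$ be the five great circles through the $5$-vertex. Each contains exactly one of the neighbouring $2$-vertices. Let $q_j$ be the second circle through that $2$-vertex. The other neighbour on $p_j$ lies on $q_{j-1}$ and $q_{j+1}$. After a cyclic shift of the indices, this is (II). ∎

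## 7. Proof of the theorem

Let $R$ be irreducible of rank $n\ge9$. For each flat of corank three, list the ranks of its components in nonincreasing order. Choose a flat $F$ whose list is lexicographically least, and put $B=R/F$.

The blocks have total rank $n-3\ge6$. Let $\lambda$ be the largest rank of a block.

### Consequences of minimality

**(E1)** *If a point $q\in B$ is attached to exactly one block, that block has rank one.*

Otherwise $\widehat q$ has rank at least three. Contract it to rank three and take an ordinary line. By (S4), the preimage of this line is a reducible corank-one flat of $\widehat q$. Replacing the block by this flat lowers the list.

**(E2)** *Every lift $\widehat q$ of a point has rank at least $\lambda$.*

Otherwise a block $C$ of rank $\lambda$ lies outside $\widehat q$. Take the preimage of $q$ and replace its component $C$ by a corank-one flat of $C$. The result has corank three and a lower list.

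**(E3)** *If a three-point line has a lift of type $A$, the sizes of its three parts differ by at most one.*

Otherwise moving a vertex from a largest part to a smallest part lowers the list.

Call a point of $B$ *light* if it is attached to at most one block. From (E1) and (E2) we get:

**(L1)** If $q$ is light, then $\lambda\le2$ and any block attached to $q$ has rank one. If $\lambda=2$, then $q$ is attached to a block.

We also have:

**(L2)** If a three-point line contains a light point $q$, the blocks attached to the line and missing $q$ have total rank at most one.

In case (ii) of Lemma 4.2 there is no such block. In case (i), one of the two parts corresponding to $q$ is a singleton. By (E3) the third part has size at most two.

Now apply Lemma 6.1 to $B$.

### Alternative (II) is impossible

We first show that $q_0$ is light. By Lemma 2.1(a), a block missing the five-point line is attached to every $q_j$. By (T), applied to $\ell_1$, there is at most one such block. So $q_0$ is light unless some block $C$ is attached both to $q_0$ and to the five-point line.

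Such a block misses $p_0$, by Lemma 2.1(b). It is therefore attached to $p_1$, to $p_4$, and to one of $p_2,p_3$. By the symmetry $j\mapsto-j$, assume it is attached to $p_3$.

Since $C$ is attached to $p_4$, it misses $q_4$. The line $\ell_3=\{q_2,p_3,q_4\}$ then shows that it is attached to $q_2$. So $C$ is attached to all three points of $\ell_1=\{q_0,p_1,q_2\}$. By Lemma 4.2 it is the only block attached to $\ell_1$, and $q_0$ is light in this case too.

Thus $\lambda\le2$. Both $\ell_1$ and $\ell_4=\{q_3,p_4,q_0\}$ pass through $q_0$. By (L1) and (L2), the blocks attached to at least one of these lines have total rank at most three.

Any other block misses $p_1$, $q_2$ and $q_3$. The simple system $\{p_1,p_2,q_2\}$ shows that it is attached to $p_2$. It is therefore attached to $\ell_2=\{q_1,p_2,q_3\}$ and misses $q_3$. By (T) there is at most one such block. Hence $n-3\le3+2$, a contradiction.

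### Alternative (I) forces $R$ to be classical

Let $u,v,w$ be as in (I), and let $m\in\{3,4\}$ be the number of points of $vw$. Call a block *outer* if it misses the line $uv$. Every outer block is attached to $w$ and misses $v$.

**Step 1: $u$ is not light.**

Otherwise, by (L1) and (L2), the blocks attached to $uv$ have total rank at most two. The outer blocks then have total rank at least four, and each has rank at most two. So there are at least three of them, or two of rank two. This contradicts (T) if $m=3$. It contradicts Lemma 5.2, with $v$ and $w$ exchanged, if $m=4$.

**Step 2: opening a block.**

By Step 1 and Lemma 4.2, the lift of $uv$ is of type $A$. Its blocks are:

- a block $X$ attached to $u$ and missing $v$;
- a block $Y$ attached to both $u$ and $v$;
- possibly a block $Z$ attached to $v$ and missing $u$.

Both $X$ and $Y$ miss $w$, because $uw$ is ordinary.

Lift $\{u,v,w\}$ to a simple system of $R$. The diagram of the lift of $uv$ is a path running through $X,u,Y,v,Z$ in that order. Open $Y$ by omitting a simple root $\alpha$. The resulting contraction $B'$ has rank four and the path $u,\alpha,v,w$ as its diagram. Its flat $\langle u,\alpha,v\rangle$ is $A_3$.

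In $\langle\alpha,v,w\rangle$, the rectangle of $(\alpha,w)$ has $m-1$ rows, and its bottom row is thin. If $m=3$, or if the middle row has a side point, then $B'$ is classical by Lemma 5.1(ii). In that case $R$ is classical by Proposition 4.3.

It remains to rule out the case where $m=4$ and the middle row has no side point. Assume we are in this case. The left side of the rectangle is then the three-point line $\{w,v,(0,1)\}$ of $B'$. By Lemma 2.2 and (T), there is at most one outer block. Call it $P$ if it exists.

**Step 3: $w$ is light in $B$.**

Otherwise $Z$ and $P$ both exist and are attached to $w$. In $B'$ both are then attached to the left side, so that line has a lift of type $A$. Since $Z$ is attached to $v$ and $w$, it misses $(0,1)$.

Write the points of the line $vw$ of $B$ in cyclic order as $w,v,w',v'$. The last three correspond to the bottom, middle and top rows. The block $P$ misses $v$, and $Z$ misses $v'$ by Lemma 2.2. By Lemma 2.1(a), both blocks are attached to $w'$. By Lemma 2.2, both are attached to the leftmost point $t$ of the middle row.

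The vertical line $tw$ is long by Lemma 2.1(b). It contains no bottom point, because $t$ is inner and the bottom row is thin. So it has exactly three points. Its points $t$ and $w$ share two blocks, contrary to (T).

**Step 4: the final count.**

By Step 3 and (L1), all blocks have rank at most two, and the outer blocks have total rank at most one. So $X,Y,Z$ have total rank at least five. It follows that $Z$ exists, that $\lambda=2$, and that one of $Y,Z$ has rank two.

If there were no outer block, then $X,Y,Z$ would all have rank two. But (L1) requires a block of rank one attached to $w$. So $P$ exists. Since $w$ is light, $Z$ misses $w$.

Now $Y$ and $Z$ are both attached to $v$ and miss $w$. One of them has rank two, and $P$ is a further block attached to the four-point line $vw$. This contradicts Lemma 5.2(b).

The remaining case of Step 2 is therefore impossible, and $R$ is classical. ∎
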